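\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Ordinary primes and points of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11A07, 11B65, 11G50, 14F40}

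\begin{document}

\begin{abstract}
Every abelian variety over a number field is conjectured to have infinitely many primes of ordinary reduction. Fix $g$, $h$ and $\varepsilon>0$, and consider the principally polarized abelian varieties over $\Qb$ of dimension $g$ with Mumford--Tate group $\mathrm{GSp}_{2g}$ and stable Faltings height at most $h$. We prove that all but finitely many of them are ordinary at a proportion at least $1-\varepsilon$ of the places. No bound on the field of definition is assumed. We obtain a similar result for the Hasse--Witt matrices of any smooth projective family. We also show that the proportion $\delta$ of places at which an algebraic number $z$ satisfies
$$\sum_{n=0}^{p-1}\binom{2n}{n}^{s}z^n\equiv0$$
obeys $\delta^2\log[\Q(z):\Q]\le C_s(1+h(z))$. The conjecture itself is not settled, since finitely many exceptions remain for each height bound.
\end{abstract}

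\maketitle

\section{Introduction}

Let $p$ be an odd prime. By a classical result of Deuring, the curve $y^2=x(x-1)(x-\lambda)$ is ordinary in characteristic $p$ if and only if
\begin{equation}\label{eq:deuring}
\sum_{n=0}^{(p-1)/2}\binom{2n}{n}^2\Big(\frac{\lambda}{16}\Big)^n\ne0 .
\end{equation}
For a fixed algebraic number $\lambda\neq0,1$ this holds at infinitely many primes (see Serre \cite{Se}). A conjecture usually attributed to Serre predicts that every abelian variety over a number field has infinitely many ordinary primes, and even a set of positive density. The weak ordinarity conjecture of Musta\c t\u a and Srinivas \cite{MS} extends the first assertion to the action of Frobenius on $H^w(X,\OO_X)$ for smooth projective $X$.

Ogus \cite{Og}, following Katz, proved the conjecture for abelian surfaces, and Sawin \cite{Sa} found the density. K3 surfaces were treated in \cite{BZ}. In higher dimension there are results of Noot \cite{N}, Pink \cite{Pi} and Fit\'e \cite{Fi} for special Mumford--Tate groups. These arguments compare the divisibility of a Frobenius trace with the Weil bound, and they do not reach the generic group $\mathrm{GSp}_{2g}$ when $g\ge3$. In a different direction, Matsusaka \cite{Ma} and Bachmann \cite{Ba} recently used determinants to show that certain truncated harmonic sums are nonzero modulo infinitely many primes.

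We measure sets of primes as follows. For a place $v$ of a number field $K$, put $n_v=[K_v:\Q_v]/[K:\Q]$, and let $|\cdot|_v$ extend the usual absolute value of $\Q_v$. If $v$ is finite, let $p_v$ be its residue characteristic. For a set $\Sigma$ of finite places define
$$\delta(\Sigma)=\limsup_{y\to\infty}\frac1{\log y}\sum_{v\in\Sigma,\ p_v\le y}n_v\frac{\log p_v}{p_v}\in[0,1].$$
This number is subadditive in $\Sigma$. It does not change if we alter finitely many places, or pass to the places above $\Sigma$ in a finite extension of $K$. If $\delta(\Sigma)<1$, then the places outside $\Sigma$ lie above a set of rational primes of positive lower logarithmic density. We write $h$ for the absolute logarithmic Weil height.

Our first theorem concerns sums like \eqref{eq:deuring}.

\begin{theorem}\label{thm:sums}
Let $f(z)=\sum_{n\ge0}a_nz^n\in1+z\Z[[z]]$ have a positive radius of convergence and satisfy a nonzero linear differential equation over $\Q(z)$. Suppose that $a_{pn+j}\equiv a_na_j\pmod p$ for all primes $p$, all $n\ge0$ and all $0\le j<p$. For $z\in\Qb$, let $\Sigma_z$ be the set of finite places $v$ of $\Q(z)$ at which $z$ is integral and
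$$\sum_{n=0}^{p_v-1}a_nz^n\equiv0\pmod v.$$
Then there is a constant $C=C(f)$ such that
\begin{equation}\label{eq:sums}
\delta(\Sigma_z)^2\,\log[\Q(z):\Q]\le C\,(1+h(z))\qquad\text{for all }z\in\Qb.
\end{equation}
\end{theorem}

\begin{remark}
The hypotheses hold for $\binom{2n}n^s$, for $(sn)!/n!^s$ and for the Ap\'ery numbers (cf.\ \cite{Ge}). The logarithm in \eqref{eq:sums} cannot be replaced by a function of faster growth. Indeed, let the curve in \eqref{eq:deuring} have endomorphism ring $\Z[\ell\sqrt{-1}]$ with $\ell$ prime. Then $\delta=1/2$, $[\Q(\lambda):\Q]\gg\ell$ and $h(\lambda)\ll\log\ell$. Theorem \ref{thm:sums} also contains the known finiteness of singular moduli of bounded height (see \cite{Po}).
\end{remark}

Now let $S$ be a smooth, geometrically irreducible, quasi-projective variety of positive dimension over a number field $k$. Let $h$ be the height attached to a projective embedding of $S$. Let $X\to S$ be smooth and projective, and fix $w\ge1$. By the \emph{Hasse--Witt rank} of a projective variety in characteristic $p$ we mean the rank of the matrix of Frobenius on $H^w(\OO)$. For almost all primes $\fp$ of $k$ the family can be reduced modulo $\fp$, and we let $r_\fp$ be the Hasse--Witt rank of the generic fibre of this reduction. For $x\in S(\Qb)$, let $\Sigma(X_x)$ be the set of places $v\mid\fp$ of $k(x)$ at which the reduction of $X_x$ has Hasse--Witt rank less than $r_\fp$. This set is well defined up to finitely many places.

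\begin{theorem}\label{thm:fam}
{\rm(i)} For any $h_0\ge0$ and $\varepsilon>0$, the points $x\in S(\Qb)$ with $h(x)\le h_0$ and $\delta(\Sigma(X_x))>\varepsilon$ are not Zariski dense in $S$.

{\rm(ii)} If $S$ is a curve, then there is a constant $C$ such that
$$\delta(\Sigma(X_x))^2\,\log[k(x):\Q]\le C\,(1+h(x))\qquad\text{for all }x\in S(\Qb).$$
\end{theorem}

For an abelian variety $A$ over $\Qb$, choose a model over a number field and let $\delta(A)$ be the value of $\delta$ on its set of non-ordinary places. This does not depend on the model. Here is our main result.

\begin{theorem}\label{thm:ab}
{\rm(i)} Let $g\ge1$, $h_0\in\mathbb R$ and $\varepsilon>0$. Up to isomorphism, there are only finitely many principally polarized abelian varieties $A$ over $\Qb$ of dimension $g$, with Mumford--Tate group $\mathrm{GSp}_{2g}$ and stable Faltings height at most $h_0$, such that $\delta(A)>\varepsilon$. In particular, only finitely many with this dimension, group and height bound can fail to have infinitely many ordinary primes.

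{\rm(ii)} Let $S$ be a curve, and let $A\to S$ be a principally polarized abelian scheme whose monodromy group is Zariski dense in $\mathrm{Sp}_{2g}$. Then there is a constant $C$ such that
$$\delta(A_x)^2\,\log[k(x):\Q]\le C\,(1+h(x))\qquad\text{for all }x\in S(\Qb).$$
\end{theorem}

\begin{remark}
Part (ii) applies to the Jacobians of $y^2=P(x)(x-t)$, where $P$ is squarefree of degree $2g$ (see \cite[Theorem 10.1.16]{KS}). So if $t$ is a root of unity of large order $m$, this curve is ordinary outside a set of places with $\delta=O((\log m)^{-1/2})$.
\end{remark}

\begin{remark}
Theorem \ref{thm:ab} falls short of Serre's conjecture in three ways. It treats only the generic Mumford--Tate group. Its finite exceptional sets are not shown to be empty, so its content lies in points whose degree is large compared with their height. Finally, $\delta$ counts places of all residue degrees, so we obtain infinitely many ordinary primes but not a positive Dirichlet density of them in the field of definition.
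\end{remark}

The proofs rest on one observation. The Hasse--Witt determinant is obtained by applying a fixed linear form to a horizontal section modulo $p$ of degree $O(p)$. If it vanishes at $x$, then this section vanishes along the leaf through $x$ to order $p$. We construct one polynomial of small height that is divisible by high powers of these sections for all $p$ in a long range. It must then vanish to high order along the leaves of all conjugates of $x$, and a zero estimate shows that these conjugates lie on a hypersurface of bounded degree.

The use of congruences at many primes to force an auxiliary function to vanish comes from the work of the Chudnovskys \cite{CC}, Andr\'e \cite{A1} and Bost \cite{Bo}. Differential equations were used to bound the zeros of truncated series modulo one prime by Heath-Brown \cite{HB}, following Stepanov. Our zero estimate is a form of Shidlovskii's lemma \cite{Sh,BB}.

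Theorems 1.1--1.3 are proved in Sections 2--4 in turn, and Section 5 contains two conjectures.

\section{Proof of Theorem 1.1}

We first prove a general statement on connections.

Let $k$ be a number field and $\fo=\OO_k[1/N]$, where $N\ge1$ is a multiple of the discriminant of $k$. We may replace $N$ by a multiple at any time. A \emph{chart} is an $\fo$-algebra $B$ that is \'etale and free of finite rank over some ring $\fo[t_1,\dots,t_n,1/\Delta]$, with $n\ge1$ and $\Delta\ne0$, such that $B\otimes_\fo\Qb$ is a domain. Put $S=\Spec(B\otimes k)$ and $\partial_i=\partial/\partial t_i$. Since $B$ is \'etale, $\partial^\alpha B\subset\alpha!\,B$ for every multi-index $\alpha$.

Fix generators $x_1,\dots,x_s$ of the $\fo$-algebra $B$ that include $t_1,\dots,t_n$. Let $B_D$ be the $\fo$-span of the monomials of degree at most $D$ in them. By generic freeness we may assume that $\bigoplus_DB_D/B_{D-1}$ has no $\fo$-torsion. Then
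\begin{equation}\label{eq:sat}
B\cap(B_D\otimes k)=B_D\qquad\text{for all }D.
\end{equation}
For $x\in S(\Qb)$, put $\|x\|_v=\max(1,|x_1(x)|_v,\dots,|x_s(x)|_v)$ and $h(x)=\sum_vn_v\log\|x\|_v$.

Let $V$ be a free $B$-module with basis $Y_1,\dots,Y_r$ and an integrable connection, that is, commuting operators $\partial_1,\dots,\partial_n$ satisfying the Leibniz rule. Let $\omega:V\to B$ be a nonzero linear form, and let $\cP$ be a set of primes of $\fo$. We write $p$ for the residue characteristic of $\fp\in\cP$. Assume that there is an integer $c_0\ge1$ with the following properties.
\begin{itemize}
\item[(a)] For each $T\ge1$ there is a positive integer $q_T\le c_0^T$ such that $q_T\,\partial^\alpha V\subset\alpha!\,V$ whenever $|\alpha|\le T$.
\item[(b)] For each $\fp\in\cP$ there is $R_\fp\in V$, with coordinates in $B_{c_0p}$, such that $\partial_iR_\fp\in\fp V$ for all $i$ and $\omega(R_\fp)\notin\fp B$.
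\end{itemize}
Let $\Sigma(x)$ be the set of places $v$ of $k(x)$ that lie above some $\fp\in\cP$ and satisfy $\|x\|_v=1$ and $|\omega(R_\fp)(x)|_v<1$.

\begin{proposition}\label{prop}
{\rm(i)} For any $h_0\ge0$ and $\varepsilon>0$, the points $x\in S(\Qb)$ with $h(x)\le h_0$ and $\delta(\Sigma(x))>\varepsilon$ are not Zariski dense in $S$.

{\rm(ii)} If $n=1$ and $V\otimes k$ has regular singularities, then there is a constant $C$ such that
$\delta(\Sigma(x))^2\log[k(x):\Q]\le C(1+h(x))$ for all $x\in S(\Qb)$.
\end{proposition}

Below, $c,c_1,c_2,\dots$ denote constants $\ge1$ that depend only on the data above. The value of $c$ may change from line to line.

Extend the $\partial_i$ to derivations of $B[Y]=\Sym V$, and extend $\omega$ to a homomorphism of $B$-algebras $B[Y]\to B$. Let $B_D[Y]_e$ be the set of forms of degree $e$ with coefficients in $B_D$. It is spanned by the monomials of degree at most $D$ in the $x_j$ and degree $e$ in the $Y_j$, which we call monomials of type $(D,e)$. With $u=(u_1,\dots,u_n)$, define
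$$\tau(F)=\sum_\alpha\omega(\partial^\alpha F)\frac{u^\alpha}{\alpha!}\in(B\otimes k)[[u]],$$
and let $\tau_x(F)\in k(x)[[u]]$ be its value at $x$. By the Leibniz rule, $\tau$ and $\tau_x$ are ring homomorphisms, and they carry $\partial_i$ to $\partial/\partial u_i$. On $B$, the map $\tau_x$ is the Taylor expansion at $x$. Let $I\subset B[Y]$ be the ideal generated by the homogeneous $F$ with $\tau(F)=0$.

\begin{lemma}\label{lem:size}
Let $x\in S(\Qb)$, let $e,T\ge1$ and put $D=eT$. There are numbers $A_v\ge1$, indexed by the places of $k(x)$, such that
$$\sum_vn_v\log A_v\le c_1(1+h(x))D$$
and $|\xi|_v\le A_v$ for every coefficient $\xi$ of degree at most $T$ of $\tau_x(\mu)$, where $\mu$ is any monomial of type $(D,e)$.
\end{lemma}

\begin{proof}
Write $\partial_ix_j$, the coordinates of $\partial_iY_j$, and $\omega(Y_j)$ as fixed polynomials in $x_1,\dots,x_s$ over $\fo$. Let $G$ be one of the $x_j$ or $Y_j$. By induction on $|\alpha|$, the element $\omega(\partial^\alpha G)$ is given by a polynomial of degree at most $c(|\alpha|+1)$. Its coefficients lie in $N^{-c(|\alpha|+1)}\OO_k$, and at each infinite place their absolute values have sum at most $c^{|\alpha|+1}|\alpha|!$.

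We have $|\alpha|!\le n^{|\alpha|}\alpha!$, and $|\alpha!|_v\ge p_v^{-|\alpha|}$ for finite $v$. So for $v\mid N\infty$, the coefficient of $u^\alpha$ in $\tau_x(G)$ has absolute value at most $(c\|x\|_v^c)^{|\alpha|+1}$.

Now let $v\nmid N\infty$ and $|\alpha|\le T$. The elements $\partial^\alpha x_j/\alpha!$ and $q_T\,\omega(\partial^\alpha Y_j)/\alpha!$ lie in $B$, and hence in $B_{c(|\alpha|+1)}$ by \eqref{eq:sat}. So their values at $x$ are bounded by $\|x\|_v^{c(|\alpha|+1)}$.

A monomial of type $(D,e)$ has at most $2D$ factors, and $e$ of them are among the $Y_j$. A multi-index with $|\alpha|\le T$ is a sum of $2D$ multi-indices in at most $2^{T+2nD}$ ways. Thus we may take $A_v=c^D\|x\|_v^{cD}$ for $v\mid N\infty$, and $A_v=|q_T|_v^{-e}\|x\|_v^{cD}$ otherwise. Since $q_T^e\le c_0^D$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:aux}
There is a constant $c_2$ with the following property. Let $m\ge c_2$ and $\Lambda\ge2$ be integers, and let $T$ be a sufficiently large integer. Put
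$$e=m\Lambda,\qquad D=eT,\qquad j_p=\lfloor\Lambda T/p\rfloor .$$
Then there is an $\OO_k$-linear combination $F\notin I$ of monomials of type $(D,e)$ such that
\begin{equation}\label{eq:cong}
F\in I+\fp^{j_p}B[Y]+R_\fp^{\,j_p}B[Y]\qquad\text{for all }\fp\in\cP\text{ with }T<p\le\Lambda T,
\end{equation}
and all conjugates of its coefficients have absolute value at most $\exp(c_2m^{-1}\Lambda T\log\Lambda)$.
\end{lemma}

\begin{proof}
For $a,b\ge0$, let $\cR_{a,b}$ be the image of $B_a[Y]_b$ in $B[Y]/I$. Then $\cR=\bigoplus_{a,b}\cR_{a,b}$ is a finitely generated bigraded $\fo$-algebra. The map that sends $F\in\cR_{a,b}$ to $\tau(F)z_1^az_2^b$ embeds it in $(B\otimes k)[[u]][z_1,z_2]$. Hence $\cR$ has no $\fo$-torsion, and $\cR\otimes k'$ is a domain for every finite extension $k'/k$. By \cite[9.7.7]{EGA}, $\cR/\fp\cR$ is a domain for almost all $\fp$, and so for all $\fp$ with $p>T$.

Let $\chi(a,b)$ be the rank of $\cR_{a,b}$ over $\fo$. Let $\rho(b)$ be the rank over $B$ of the part of degree $b$ of $B[Y]/I$. For fixed $b$, the module $\bigoplus_a\cR_{a,b}\otimes k$ is finitely generated of rank $\rho(b)$ over the graded domain $\bigoplus_aB_a\otimes k$, which has dimension $n+1$. Therefore
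$$\chi(a,b)\sim\kappa\,\rho(b)\,a^n\qquad(a\to\infty),$$
where $\kappa>0$ does not depend on $b$. The function $\rho$ is the Hilbert function of a graded algebra generated in degree one, and it is positive because $\omega\ne0$. So it is a nonzero polynomial for large $b$. If $c_2$ is large, it follows that $\rho(e-j)\ge(1-c/m)\rho(e)$ for $0\le j\le e/m$.

Let $T<p\le\Lambda T$ and $j=j_p$. Then $j\le e/m$ and $jp\le D/m$. Put $\chi=\chi(D,e)$ and $\chi'=\chi(D-jc_0p,\,e-j)$. For large $T$ we get, uniformly in $p$,
$$\chi-\chi'\le\frac cm\,\chi .$$
View $R_\fp$ as an element of $\cR_{c_0p,1}$. It is nonzero modulo $\fp$, since $\omega$ kills $I$ and $\omega(R_\fp)\notin\fp B$. As $\cR/\fp\cR$ is a domain, multiplication by $R_\fp^j$ from $\cR_{D-jc_0p,\,e-j}$ to $\cR_{D,e}$ is injective modulo $\fp$. Hence the subgroup
$$\fp^j\cR_{D,e}+R_\fp^j\,\cR_{D-jc_0p,\,e-j}$$
has index $(\#\fo/\fp)^{j(\chi-\chi')}$ in $\cR_{D,e}$. The intersection of all these subgroups has index at most $H^{[k:\Q]\chi}$, where
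$$\log H=\frac cm\sum_{T<p\le\Lambda T}j_p\log p\le\frac cm\,\Lambda T\,(\log\Lambda+o(1))\qquad(T\to\infty)$$
by the prime number theorem.

Choose $\chi$ monomials of type $(D,e)$ that form a basis of $\cR_{D,e}\otimes k$, and multiply them by a fixed $\Z$-basis of $\OO_k$. By the box principle, some nonzero integer combination of these $[k:\Q]\chi$ elements, with coefficients bounded by $H$, lies in the intersection. This is the required $F$.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $0<\varepsilon<1$ and $h_0\ge0$. There is a positive integer $e\le\exp(c_3(1+h_0)/\varepsilon^2)$ with the following property. If $h(x)\le h_0$ and $\delta(\Sigma(x))>\varepsilon$, then for arbitrarily large $T$ there is $F\in B_{eT}[Y]_e$ with $F\notin I$ and $\ord\tau_x(F)>T$.
\end{lemma}

\begin{proof}
Put
$$m=\lceil8c_2/\varepsilon\rceil,\qquad\Lambda=\lceil\exp(8c_1m(1+h_0)/\varepsilon)\rceil,\qquad e=m\Lambda .$$
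Let $\Sigma_T$ be the set of $v\in\Sigma(x)$ with $T<p_v\le\Lambda T$. There are arbitrarily large powers $T$ of $\Lambda$ such that
\begin{equation}\label{eq:window}
\sum_{v\in\Sigma_T}n_v\frac{\log p_v}{p_v}\ge\varepsilon\log\Lambda,
\end{equation}
for otherwise summation over these powers would give $\delta(\Sigma(x))\le\varepsilon$. Take such a $T$, so large that all primes $p>T$ are unramified in $k(x)$. Let $F$ be given by Lemma \ref{lem:aux}, and let $\xi$ be a coefficient of degree at most $T$ of $\tau_x(F)$.

Let $v\in\Sigma_T$ lie above $\fp$. Since $p>T$ and $\|x\|_v=1$, the map $\tau_x$ induces a homomorphism
$$B[Y]\longrightarrow\OO_v[u]/(u)^{T+1}$$
that kills $I$. It sends $R_\fp$ to a multiple of $p$. Indeed, the constant term is $\omega(R_\fp)(x)$, and $\partial^\alpha R_\fp\in\fp V$ for $\alpha\ne0$. So \eqref{eq:cong} gives $|\xi|_v\le p^{-j_p}$. Note that $j_p\ge\Lambda T/(2p)$.

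At all other places we use Lemma \ref{lem:size} and the bound for the coefficients of $F$. The number of monomials is $T^{O(1)}$. If $\xi\ne0$, then the product formula and \eqref{eq:window} give
\begin{align*}
0=\sum_vn_v\log|\xi|_v
&\le c_1(1+h_0)m\Lambda T+\frac{c_2}m\Lambda T\log\Lambda-\frac\varepsilon2\Lambda T\log\Lambda+O(\log T)\\
&\le-\frac\varepsilon4\Lambda T\log\Lambda+O(\log T).
\end{align*}
This is false for large $T$. Hence $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:zero}
For each $e\ge1$ there is an integer $M$ with the following property. If $T$ is large, $F\in B_{eT}[Y]_e$, $F\notin I$ and $\ord\tau_x(F)>T$, then some nonzero $G\in B_{MT}\otimes k$ vanishes at $x$ to order at least $T/2$. Under the hypotheses of Proposition \ref{prop}{\rm(ii)} we can take $M\le(2e)^{c_4}$.
\end{lemma}

\begin{proof}
Let $\mathbb K$ be the fraction field of $B$; its field of constants is $k$. Put $E=\mathbb K[Y]_e$, a space of dimension $r_e\le(e+1)^r$. We take coordinates in $E$ and its exterior powers with respect to the monomials in the $Y_j$. Call a subspace \emph{stable} if every $\partial_i$ preserves it.

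We claim that there is $M_0=M_0(e)$ such that every stable line in $\bigwedge^dE$, for $1\le d\le r_e$, contains a nonzero vector with coordinates in $B_{M_0}\otimes k$. The sum of all stable lines in $\bigwedge^dE$ is a direct sum of finitely many of them, say of the lines $\mathbb K\Pi_l$. Write $\partial_i\Pi_l=a_{il}\Pi_l$. Rescale the $\Pi_l$ so that $a_{il}=a_{il'}$ for all $i$ whenever $\mathbb K\Pi_l$ and $\mathbb K\Pi_{l'}$ are isomorphic connections. If $\sum b_l\Pi_l$ spans a stable line, then all lines $\mathbb K\Pi_l$ with $b_l\ne0$ are isomorphic to it. So the ratios of the nonzero $b_l$ are constants, and the line is spanned by a $k$-linear combination of the $\Pi_l$. Multiplying the $\Pi_l$ by a common denominator proves the claim.

Under the hypotheses of Proposition \ref{prop}(ii) we can take $M_0\le c\,e\,r_e$. To see this, extend $V\otimes k$ to a vector bundle $\overline V$ with logarithmic connection on the smooth completion of $S$. A stable line gives a line subbundle of $\bigwedge^d\Sym^e\overline V$ with logarithmic connection. Each of its residues is a sum of $de$ eigenvalues of a residue of $\overline V$. By the residue theorem its degree is at least $-cde$. By the Riemann--Roch theorem it has a nonzero section over $S$ with poles of order $O(de)$ at the boundary. The coordinates of this section also have poles of order $O(de)$. They lie in $B_{cde}\otimes k$, because the section ring of the boundary divisor is finitely generated.

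Now let $E_F\subset E$ be the span of all $\partial^\alpha F$, and let $d$ be its dimension. It has a basis $F_l=\partial^{\alpha_l}F$ with $|\alpha_l|<d$. The vector
$$W=F_1\wedge\dots\wedge F_d$$
spans a stable line, and its coordinates lie in $B_{d(eT+cd)}$. Let $\Pi$ be a vector on this line given by the claim. Let $Q$ be a nonzero coordinate of $W$, and let $Q_0$ be the corresponding coordinate of $\Pi$. Then
\begin{equation}\label{eq:prop}
Q_0W=Q\,\Pi .
\end{equation}
As $F\notin I$, the linear form $\omega$ is nonzero on $E_F$. So the contraction $\iota_\omega\Pi$ has a nonzero coordinate $P$, and $P\in B_{M_0+ce}\otimes k$. If $P(x)=0$, we take $G=P^T$.

Suppose that $P(x)\ne0$. Extend scalars from $B$ to $k(x)[[u]]$ by the Taylor expansion at $x$. Then $\tau_x$ becomes a linear form on the forms of degree $e$, congruent to $\omega$ modulo $(u)$. Hence $\iota_{\tau_x}\Pi$ has a coordinate that is a unit. On the other hand, each $\tau_x(F_l)$ has order greater than $T-d$, and so does each coordinate of $\iota_{\tau_x}W$. Contracting \eqref{eq:prop} with $\tau_x$, we see that $Q$ vanishes at $x$ to order greater than $T-d\ge T/2$. We take $G=Q$.

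In both cases any $M\ge M_0+ce+2er_e$ works for large $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
We may assume that $\varepsilon<1$. Let $h(x)\le h_0$ and $\delta(\Sigma(x))>\varepsilon$. Take $e$, $T$ and $F$ from Lemma \ref{lem:vanish}, and then $M$ and $G$ from Lemma \ref{lem:zero}. Note that $M$ depends on $h_0$ and $\varepsilon$ but not on $x$.

Take the norm of $G$ down to $k[t,1/\Delta]$ and clear the power of $\Delta$ in its denominator. Since multiplication by each $x_j$ is given by a fixed matrix, we get a nonzero polynomial $G^*\in k[t]$ of degree at most $cMT$. The covering splits over the completed local ring at $t(x)\in\Qb^n$, so $G^*$ vanishes at $t(x)$ to order at least $T/2$. The same holds at every point of the set $Z$ of conjugates of $t(x)$ over $k$.

(ii) Here $n=1$, so $\#Z\le2cM$ and $[k(x):\Q]\le cM\le c(2e)^{c_4}$. If $\delta(\Sigma(x))>0$, we take $h_0=h(x)$ and $\varepsilon=\delta(\Sigma(x))/2$. The bound for $e$ in Lemma \ref{lem:vanish} then gives the assertion.

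(i) We use the following theorem of Waldschmidt \cite{W} and Skoda \cite{Sk}. If a nonzero polynomial of degree $d$ on $\mathbb C^n$ vanishes to order at least $l$ on a finite set, then some nonzero polynomial of degree at most $nd/l$ vanishes on that set.

So $Z$ lies on a hypersurface of degree at most $M'=2ncM$. In other words, the matrix $(z^\beta)$, with rows $z\in Z$ and columns $|\beta|\le M'$, has dependent columns. Choose a minimal dependent set of columns. The relation among them is unique up to a scalar. By Galois invariance we may take its coefficients in $k$. By Cramer's rule they are proportional to minors of bounded size, whose entries have height at most $M'h_0$. So the projective height of the relation is bounded in terms of $M'$ and $h_0$. By Northcott's theorem over $k$, there are only finitely many such relations. Thus $t(x)$ lies in a finite union of hypersurfaces that does not depend on $x$.
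\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
Let $y^{(r)}=\sum_{j<r}b_jy^{(j)}$ be the homogeneous equation of least order for $f$ over $\Q(z)$. Choose a chart $B=\Z[1/N][z,1/\Delta]$ that contains the $b_j$. Let $V$ have basis $Y_0,\dots,Y_{r-1}$, with
$$\partial Y_j=-Y_{j-1}-b_jY_{r-1}\qquad(Y_{-1}=0).$$
Then
$$\partial\sum_{j<r}y^{(j)}Y_j=\Big(y^{(r)}-\sum_{j<r}b_jy^{(j)}\Big)Y_{r-1}.$$
Let $\omega$ be the coefficient of $Y_0$.

The series $f$ is a $G$-function. By the theorem of the Chudnovskys, its minimal equation satisfies Galochkin's condition. This condition is preserved by duality and implies regular singularities (see \cite[Chapters IV and VI]{A1} or \cite{DGS}). For $V$ it is exactly condition (a).

Put $f_p(z)=\sum_{n<p}a_nz^n$. The congruences for $a_n$ say that $f(z)\equiv f_p(z)f(z^p)\pmod p$. The series $f(z^p)$ is invertible and has derivative zero modulo $p$. So $f_p$ satisfies the differential equation modulo $p$ for almost all $p$. Since $f_p(0)=1$, condition (b) holds for almost all $p$ with $R_p=\sum_{j<r}f_p^{(j)}Y_j$. Proposition \ref{prop}(ii) now gives \eqref{eq:sums} when $\Delta(z)\ne0$. The finitely many remaining $z$ are covered by enlarging $C$.
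\end{proof}

\section{Proof of Theorem 1.2}

Both assertions allow us to replace $S$ by a dense open subset. So we may assume that $S=\Spec(B\otimes k)$ for a chart $B$, and that $X$ extends to a smooth projective scheme $\cX$ over $B$. The height used in Section 2 is at most $c(1+h(x))$, since its coordinates are regular functions on $S$.

After further shrinking, all Hodge and de Rham cohomology modules of $\cX/B$ are free, and hence commute with base change. Put
$$H=H^w_{\rm dR}(\cX/B),\qquad L=H^w(\cX,\OO).$$
Give $H$ the Gauss--Manin connection \cite{KO}, which has regular singularities \cite{K1}. Let $\pi:H\to L$ be the natural map. Fix a basis of $H$ and a basis $s_1,\dots,s_g$ of $L$.

The next lemma is essentially known (cf.\ \cite[Chapter V]{A1}). Its proof uses Dwork's argument with the Frobenius structure.

\begin{lemma}\label{lem:gal}
Let $d$ be the largest dimension of a fibre of $\cX/B$, and put $d_T=\operatorname{lcm}(1,\dots,T)$. Then $d_T^{2d}\,\partial^\alpha H\subset\alpha!\,H$ whenever $|\alpha|\le T$.
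\end{lemma}

\begin{proof}
It suffices to prove this after completion at each prime $\ell\le T$ with $\ell\nmid N$. Let $\sigma$ be the lift of Frobenius to the $\ell$-adic completion $\widehat B$ with $\sigma(t_i)=t_i^\ell$, and put $\widehat H=H\otimes\widehat B$. Crystalline cohomology provides a horizontal linear map $\sigma^*\widehat H\to\widehat H$ whose image contains $\ell^d\widehat H$ (see \cite[\S1]{BO} and \cite[\S7]{K2}).

Let $j$ be the least integer with $\ell^j>T$. Let $\Phi:\sigma^{j*}\widehat H\to\widehat H$ be the $j$-th iterate of this map. For $y\in\widehat H$, horizontality and the chain rule give
$$\sum_\alpha\partial^\alpha\Phi(1\otimes y)\frac{u^\alpha}{\alpha!}
=\sum_\alpha\Phi(1\otimes\partial^\alpha y)\prod_{i=1}^n\frac{\big((t_i+u_i)^{\ell^j}-t_i^{\ell^j}\big)^{\alpha_i}}{\alpha_i!}.$$
Modulo $(u)^{T+1}$, each $(t_i+u_i)^{\ell^j}-t_i^{\ell^j}$ is a multiple of $\ell$. Also $\ell^a/a!\in\Z_\ell$ for all $a\ge0$. So the coefficients of degree at most $T$ on the left lie in $\widehat H$. By the Leibniz rule, $\partial^\alpha/\alpha!$ maps the whole image of $\Phi$ into $\widehat H$ for $|\alpha|\le T$. This image contains $\ell^{dj}\widehat H$, and $\ell^j$ divides $d_T^2$.
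\end{proof}

\begin{lemma}\label{lem:frob}
There is a constant $c$ with the following property. For almost all $\fp$ there are $y_1,\dots,y_g\in H$, with coordinates in $B_{cp}$, such that $\partial_iy_j\in\fp H$ for all $i,j$, and $\pi(y_j)$ reduces modulo $\fp$ to the image of $s_j$ under Frobenius.
\end{lemma}

\begin{proof}
Let $\overline S$ be the closure of $\Spec B$ in $\PP^s_\fo$. Let $\psi:\overline\cX\to\overline S$ be any projective morphism extending $\cX$; it need not be smooth. The sheaves
$$\mathcal H^i=R^i\psi_*\Omega^\bullet_{\overline\cX/\overline S},\qquad\mathcal L=R^w\psi_*\OO$$
are coherent. After enlarging $N$, the ring $\fo$ is principal, and no $\Omega^i_{\overline\cX/\overline S}$ or $\mathcal H^i$ has $\fo$-torsion. The long exact sequence for multiplication by a generator of $\fp$ then gives
$$\mathcal H^w/\fp=R^w\psi_*\big(\Omega^\bullet_{\overline\cX/\overline S}/\fp\big).$$
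The map $b\mapsto b^p$ is a morphism of complexes of abelian sheaves from $\OO$ to $\Omega^\bullet_{\overline\cX/\overline S}/\fp$. So it induces a $p$-linear map $\varphi:\mathcal L\to\mathcal H^w/\fp$.

Over $\Spec B$, the composite $\pi\circ\varphi$ is Frobenius. The map $b\mapsto b^p$ also factors through the de Rham complex of $\cX/\fp$ over the field $\fo/\fp$. Classes that come from this complex are killed by the Gauss--Manin connection, by its construction in \cite{KO}. Hence the $\varphi(s_j)$ are horizontal.

It remains to bound the degrees. Fix an integer $a$, independent of $\fp$, so large that the following conditions hold.
\begin{itemize}
\item Each $s_j$ extends to a global section of $\mathcal L(a)$.
\item Each coordinate form on $H$ extends to a map $\mathcal H^w\to\OO_{\overline S}(a)$.
\item For all $b\ge a$, we have $H^1(\overline S,\OO(b))=0$, and every global section of $\OO_{\overline S}(b)$ comes from $\PP^s_\fo$.
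\end{itemize}
By $p$-linearity, $\varphi(s_j)$ extends to a global section of $(\mathcal H^w/\fp)(ap)$. So its coordinates extend to global sections of $(\OO_{\overline S}/\fp)(ap+a)$. By the third condition they lift to $B_{ap+a}$. These lifts are the coordinates of $y_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fam}]
For a nonempty set $J\subset\{1,\dots,g\}$, put $V_J=\bigwedge^{|J|}H$. Let $\omega_J:V_J\to B$ be the map $\bigwedge^{|J|}\pi$ followed by the coefficient of $\bigwedge_{j\in J}s_j$. Taylor expansion respects exterior products, and $d_T\le3^T$. So Lemma \ref{lem:gal} shows that $V_J$ satisfies (a).

Let $\fp$ be a prime as in Lemma \ref{lem:frob} with $r_\fp>0$. Choose a minor of size $r_\fp$ of the Hasse--Witt matrix that is nonzero in $B/\fp$. It is the reduction of $\omega_J(R_\fp)$ for some $J$, where $R_\fp$ is the exterior product of $r_\fp$ of the $y_j$. Put $\fp$ into a set $\cP_J$. By Lemma \ref{lem:frob}, the data $(V_J,\omega_J,\cP_J)$ satisfy (b) whenever $\cP_J$ is nonempty. Let $\Sigma_J(x)$ be the corresponding set of places.

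If the Hasse--Witt rank of $X_x$ at a place $v\mid\fp$ is less than $r_\fp$, then the chosen minor vanishes at $x$ modulo $v$. So $\Sigma(X_x)$ is contained in $\bigcup_J\Sigma_J(x)$, apart from finitely many places. Hence
$$\del ta(\Sigma(X_x))\le2^g\max_J\delta(\Sigma_J(x)),$$
and both parts follow from Proposition \ref{prop}.
\end{proof}

\section{Proof of Theorem 1.3}

We apply Theorem \ref{thm:fam} with $w=1$. An abelian variety of dimension $g$ in characteristic $p$ is ordinary if and only if its Hasse--Witt rank is $g$. So we need to know that the generic fibre is ordinary.

\begin{lemma}\label{lem:gen}
Let $S$ be as in Theorem \ref{thm:fam}, and let $A\to S$ be a principally polarized abelian scheme of relative dimension $g$. If its monodromy group is Zariski dense in $\mathrm{Sp}_{2g}$, then $r_\fp=g$ for almost all $\fp$.
\end{lemma}

\begin{proof}
Use the notation of Section 3, with $J=\{1,\dots,g\}$ and $\omega=\omega_J$. Let $\omega_\alpha=\partial^\alpha\omega$, computed with the dual connection. In the Grassmannian over $B$ of $g$-planes in $H$, let $\mathcal Z$ be the closed subscheme on which all the $\omega_\alpha$ kill the Pl\"ucker vector.

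Suppose that $\mathcal Z$ has a complex point. This is a $g$-plane $U\subset H_b$ for some $b\in S(\mathbb C)$. Extend its Pl\"ucker vector to a horizontal section $z$ on the universal cover of $S(\mathbb C)$. All derivatives of $\omega(z)$ vanish at $b$, so $\omega(z)=0$ identically. Hence $\gamma U$ meets $\ker\pi_b$ nontrivially for every $\gamma$ in the monodromy group, and therefore for every $\gamma\in\mathrm{Sp}_{2g}(\mathbb C)$. But this group acts transitively on $\PP(H_b)$, which has dimension $2g-1$, while $\PP(U)$ and $\PP(\ker\pi_b)$ have dimension $g-1$. By a dimension count, a general translate of the first misses the second. This is a contradiction.

So $\mathcal Z$ lies above finitely many primes. Let $\fp$ be any other large prime, and put $R=y_1\wedge\dots\wedge y_g$ with the $y_j$ of Lemma \ref{lem:frob}. Frobenius has rank $g$ on the first de Rham cohomology of an abelian variety \cite{Od}. So at each closed point of $\Spec(B/\fp)$, the vector $R$ is the Pl\"ucker vector of a $g$-plane. If $\omega(R)\equiv0\pmod\fp$, then horizontality of $R$ gives
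$$\omega_\alpha(R)\equiv\partial^\alpha(\omega(R))\equiv0\pmod\fp\qquad\text{for all }\alpha,$$
and $\mathcal Z$ has a point above $\fp$. Hence the Hasse--Witt determinant $\omega(R)$ is nonzero modulo $\fp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ab}]
For a family as in Lemma \ref{lem:gen} we have $\delta(\Sigma(A_x))=\delta(A_x)$. So part (ii) follows from Theorem \ref{thm:fam}(ii).

Suppose that part (i) fails. After choosing level $3$ structures, we get an infinite set $\Xi$ of $\Qb$-points on the fine moduli space $\mathcal A_{g,3}$. Embed this space in projective space by a power of the Hodge bundle. The resulting Weil height differs from a positive multiple of the stable Faltings height by a logarithmic error (Faltings; see \cite[Chapter V, \S4]{FC}). So it is bounded on $\Xi$.

Let $S$ be a smooth dense open subset of a component of positive dimension of the Zariski closure of $\Xi$. Then $\Xi\cap S$ is dense in $S$. The variety $S$ and the universal family over it are defined over a number field $k$.

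The generic Mumford--Tate group of this family contains that of every fibre, so it is $\mathrm{GSp}_{2g}$. By \cite[Theorem 1]{A2}, the identity component of the Zariski closure of the monodromy group is a normal subgroup of $\mathrm{Sp}_{2g}$. It is not trivial, for otherwise the theorem of the fixed part would make the map $S\to\mathcal A_{g,3}$ constant. Hence it is $\mathrm{Sp}_{2g}$.

By Lemma \ref{lem:gen} and Theorem \ref{thm:fam}(i), the set $\Xi\cap S$ is not dense in $S$. This contradiction completes the proof.
\end{proof}

\section{Two conjectures}

The exponent $2$ in our inequalities arises because Lemma \ref{lem:aux} imposes congruences at all places, while only a proportion $\delta$ of them are used in Lemma \ref{lem:vanish}.

\begin{conjecture}
In Theorems \ref{thm:sums}, \ref{thm:fam}{\rm(ii)} and \ref{thm:ab}{\rm(ii)}, the factor $\delta^2$ can be replaced by $\delta$.
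\end{conjecture}

For $a_n=\binom{2n}n^s$ with $s=2,3$, complex multiplication gives infinitely many $z$ with $\delta(\Sigma_z)>0$. For larger $s$, the usual expectations about ordinary primes and unlikely intersections suggest that the height bound can be removed.

\begin{conjecture}
Let $s\ge4$ and $a_n=\binom{2n}n^s$. Then $\delta(\Sigma_z)=0$ for all but finitely many $z\in\Qb$.
\end{conjecture}

\end{document}
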